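\documentclass{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\tC}{\widetilde{\mathscr{C}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FPdim}{\mathrm{FPdim}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ve}{\mathrm{Vec}}
\newcommand{\YL}{\mathrm{YL}}
\newcommand{\Fib}{\mathrm{Fib}}

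\begin{document}

\title[Global Dimensions and Fourier Analysis]{Global Dimensions of Fusion Categories and Fourier Analysis \\ \tiny Categorical property T and categories of prime dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an uncertainty principle on the Fourier dual of the Grothendieck ring of an arbitrary complex fusion category.
It bounds the Fourier coefficients of the Plancherel weights along the Galois group in terms of conductors.
As an application, we establish the categorical property T proposed by Etingof, Nikshych and Ostrik, with the optimal constant: the only fusion categories of global dimension at most $\sqrt2$ are the trivial one and the Yang--Lee category, of dimension $(5-\sqrt5)/2$.
We also classify fusion categories of prime global dimension. They are pointed, except for the product of the Fibonacci and Yang--Lee categories.
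Neither result assumes a pivotal structure.
For spherical categories, we find all global dimensions smaller than $2$.
\end{abstract}

\maketitle

\section{Introduction}

M\"uger defined the global dimension $\dim(\sC)$ of a fusion category $\sC$ in \cite{Mug03I}. Etingof, Nikshych and Ostrik showed in \cite{ENO05} that over $\bC$ it is a totally real algebraic integer, and that $\dim(\sC)>1$ unless $\sC\simeq\Ve$. The global dimension of a unitary category is at least its rank, but in general it can be much smaller. For instance, the Yang--Lee category $\YL$, which is the Galois conjugate of the Fibonacci category $\Fib$, has dimension $(5-\sqrt5)/2=1.3819\ldots$

We address three questions about this invariant:
\begin{itemize}
\item Etingof, Nikshych and Ostrik \cite[p.~596]{ENO05}: Is $1$ isolated among the global dimensions of fusion categories? They call this statement the \emph{categorical property T}.
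\item Ostrik \cite[\S1.2]{Ost19}: Which value follows $\dim(\YL)$ among spherical categories?
\item After \cite[Example 5.1.2]{Ost19}, see \cite{Yu20,Sch21,MY26}: Is $\Fib\boxtimes\YL$ the only non-pointed category of prime global dimension?
\end{itemize}

Ostrik proved in \cite{Ost19} that a nontrivial \emph{spherical} category has dimension greater than $4/3$. In an appendix, Etingof and Ostrik showed by computer that $\dim(\YL)$ is the only such dimension below $1.3856$. The general case is Question 1.2.1 of that paper. The difficulty is that making a category spherical doubles its dimension, after which these bounds are empty. Spherical categories of dimension $2$, $3$ and $5$ were classified in \cite{Ost19}. Yu \cite{Yu20} and Schopieray \cite{Sch21} treated braided categories and further primes. Most recently Meng and Yu \cite{MY26} approached spherical categories of prime dimension through traces of cyclotomic units, and observed that the earlier method leaves a case open already for $p=13$.

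Our approach resembles an idea of Liu, Palcoux and Wu \cite{LPW21}. The Fourier dual of a Grothendieck ring is realized in the Drinfeld center. Positivity in the center therefore yields inequalities on the dual which fail for general fusion rings. Their positivity is the Schur product property, which comes from a unitary structure, and the categories in the questions above need not have one. We use instead the state space of the torus, which is a unitary representation of the modular group even for a non-unitary category. The resulting inequality is an uncertainty principle, and it answers all three questions.

In \S\ref{Sec: Duals}, we recall how the dual of the Grothendieck ring sits in the center, and what remains of this without a pivotal structure.

In \S\ref{Sec: UP}, we prove the uncertainty principle and derive a categorification obstruction, the \emph{conductor criterion}. For characters of odd conductor it has the same constant with or without a pivotal structure (Theorem~\ref{Thm: general}).

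In \S\ref{Sec: T}, we prove our main result (Theorem~\ref{Thm: T}): for every fusion category $\sC$,
\[
\dim(\sC)\le\sqrt2\quad\Longrightarrow\quad \sC\simeq\Ve\ \text{ or }\ \sC\simeq\YL .
\]

In \S\ref{Sec: Prime}, we prove that every fusion category of prime global dimension is pointed or equivalent to $\Fib\boxtimes\YL$ (Theorem~\ref{Thm: prime}).

In \S\ref{Sec: Application}, we show that the global dimensions of spherical categories in the interval $(1,2)$ are exactly $1.3819\ldots$, $1.8411\ldots$ and $1.9098\ldots$; the second is the value predicted by Ostrik. We also bound the degree of $\dim(\sC)$ in terms of its size. We do not settle the stronger question from \cite{ENO05} of whether the whole set of global dimensions is discrete.

The closest precursor of the criterion is Ostrik's inequality for formal codegrees \cite[Theorem 2.21]{Ost15}, \cite[\S3]{Ost19}, which also compares the summands of the induced unit with all objects of trivial twist. Ostrik \cite{Ost15} and Larson \cite{Lar14} bounded fusion multiplicities by writing square roots as sums of twists. Dimensions of spherical categories are also the subject of Schopieray's recent preprint \cite{Sch26}. We have not compared its statements with ours, and we claim no priority for the two spherical statements, Theorems~\ref{Thm: spherical} and~\ref{Thm: below two}.

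\tableofcontents

\section{Grothendieck Rings and Their Duals}\label{Sec: Duals}

In this section, we fix the notation and state the results we use from the literature. All categories are over $\bC$, and we refer to \cite{EGNO15} for the basic notions.

\subsection{Definitions}

Let $\sD$ be a fusion category. The algebra $K_0(\sD)\otimes\bC$ is semisimple, and the coefficient of $\one$ is a faithful trace $\tau$ on it. We write $\Irr(\sD)$ for the set of its irreducible representations.

\begin{definition}[Formal codegree, \cite{Ost09}]
For $E\in\Irr(\sD)$, the formal codegree $f_E$ is the scalar by which $\sum_X\Tr_E(X)X^*$ acts on $E$, where $X$ runs over the simple objects.
\end{definition}

The $f_E$ are totally positive algebraic integers, and a Galois conjugate of $E$ has the conjugate codegree. Their inverses are the Plancherel weights:
\begin{equation}\label{Equ: Plancherel}
\tau=\sum_{E\in\Irr(\sD)} f_E^{-1}\,\Tr_E .
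\end{equation}
The character $\FPdim$ has codegree $\FPdim(\sD)$. If $\sD$ is spherical, the character $\dim$ has codegree $\dim(\sD)$.

\begin{definition}[Fourier transform]
Let $K$ be an abelian number field with Galois group $\Gamma$ of order $n$. For $x\in K$ and a character $\chi$ of $\Gamma$, put
\[
\widehat x(\chi)=\sum_{\sigma\in\Gamma}\chi(\sigma)\,\sigma(x).
\]
We regard $\chi$ as a Dirichlet character and denote its conductor by $c_\chi$.
\end{definition}

Then $x=\frac1n\sum_\chi\widehat x(\chi)$ and $\sum_\sigma|\sigma(x)|^2=\frac1n\sum_\chi|\widehat x(\chi)|^2$. Replacing $x$ by a conjugate does not change $|\widehat x(\chi)|$.

\subsection{The Drinfeld Center}

Let $\sD$ be spherical. Its center $Z(\sD)$ is modular, and both of its Gauss sums equal $\dim(\sD)$ \cite{Mug03II}. Consider the Hilbert space with orthonormal basis $e_A$ indexed by the simple objects of $Z(\sD)$. Put
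\[
S_{A,B}=\frac{\Tr(c_{B,A}\,c_{A,B})}{\dim(\sD)},\qquad Te_A=\theta_Ae_A,
\]
where $c_{A,B}$ is the braiding and $\theta_A$ is the twist. The matrix $S$ is symmetric and unitary, and $A\mapsto S_{A,B}/S_{\one,B}$ is a character of $K_0(Z(\sD))$ for each $B$. Let $N$ be the order of $T$. We use the matrices
\[
U(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad L(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad H(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}.
\]

\begin{theorem}[Congruence property and Galois symmetry, \cite{NS10}, {\cite[Theorem II]{DLN15}}]\label{Thm: congruence}
There is a unitary representation $\rho$ of $\SL_2(\bZ/N)$ with $\rho\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)=S$ and $\rho(U(1))=T$. The entries of $S$ lie in $\bQ(\zeta_N)$. For a unit $u$ modulo $N$, the matrix $\rho(H(u))$ is a signed permutation matrix, and
\[
\sigma_u(S)=\rho(H(u))\,S,
\]
where $\sigma_u:\zeta_N\mapsto\zeta_N^u$ is applied to each entry.
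\end{theorem}

\begin{theorem}[{\cite[Theorems 2.5 and 2.13]{Ost15}}]\label{Thm: Ostrik}
There is an injective map $E\mapsto A_E$ from $\Irr(\sD)$ to the simple objects of $Z(\sD)$ such that each $B\in Z(\sD)$ acts on $E$, through the forgetful functor, by the scalar $S_{B,A_E}/S_{\one,A_E}$. Moreover,
\[
\theta_{A_E}=1,\qquad S_{\one,A_E}=\frac{\dim(A_E)}{\dim(\sD)}=\frac1{f_E}.
\]
\end{theorem}

The \emph{dimension field} $K$ of $\sD$ is generated by the dimensions of its objects. It is totally real. By the injectivity in Theorem~\ref{Thm: Ostrik}, an automorphism fixing the dimensions in $Z(\sD)$ fixes $K$. Hence $K\subset\bQ(\zeta_N)$. The same theorem shows that $K$ contains every $f_E$.

\subsection{Sphericalization}\label{Sec: sphericalization}

Now let $\sC$ be any fusion category, of rank $r$ and global dimension $D$. Its sphericalization $\tC$ is a spherical fusion category of dimension $2D$; see \cite[Remark 3.1 and Proposition 5.14]{ENO05} and \cite[\S7.21]{EGNO15}. Its objects are pairs $(X,a)$, where $a:X\to X^{**}$ is a square root of the Radford isomorphism $X\to X^{****}$. Each simple object $X$ of $\sC$ has two lifts $(X,\pm a)$. Their dimensions $\pm d_X$ are nonzero, and $D=\sum_Xd_X^2$.

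The two lifts are exchanged by $J=(\one,-\mathrm{id})$. The unit constraints of $\sC$ give $J$ a half-braiding, and in $Z(\tC)$ we have
\begin{equation}\label{Equ: J}
J\otimes J\cong\one,\qquad \dim(J)=-1,\qquad c_{J,J}=\mathrm{id}.
\end{equation}

\begin{definition}
Let $K$ be the field generated by the $d_X$, let $\Gamma$ be its Galois group, and let $n=|\Gamma|$. Let $\Irr_\pm$ be the set of $E\in\Irr(\tC)$ on which $J$ acts by $\pm1$. The weight of $E\in\Irr(\tC)$ is $g_E=2/f_E$.
\end{definition}

If $\sC$ is spherical, then $K$ is also the dimension field of $\sC$.

\begin{proposition}\label{Prop: basic}
Let $\sC$ be a fusion category.
\begin{enumerate}[(1)]
\item For each sign, $\sum_{E\in\Irr_\pm}(\dim E)^2=r$ and $\sum_{E\in\Irr_\pm}(\dim E)\,g_E=1$.
\item The numbers $1/g_E$ and $Dg_E$ are totally positive integers of $K$.
\item The $n$ characters $\sigma\circ\dim$ belong to $\Irr_-$ and have weights $\sigma(1/D)$. Thus $n\le r$, $\sum_\sigma\sigma(1/D)\le1$, and each $D/\sigma(D)$ is a unit.
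\item For $\sigma,\sigma'\in\Gamma$, we have $\sum_X\sigma(d_X)\sigma'(d_X)=\delta_{\sigma,\sigma'}\,\sigma(D)$. The different of $K$ divides $D$.
\item The set $\Irr_+$ is $\Irr(\sC)$, and $1/g_E$ is the formal codegree computed in $\sC$. In particular $\FPdim(\sC)\in K$. If $\FPdim(\sC)$ is rational, then it equals $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
The central idempotents $(1\pm J)/2$ split $K_0(\tC)\otimes\bC$ into two algebras of dimension $r$. This and Equation \eqref{Equ: Plancherel}, evaluated at $1\pm J$, give (1).

In the sum defining $f_E$, the terms of the two lifts of $X$ act equally on $E$. So $f_E/2$ is an algebraic integer, and for $E\in\Irr_+$ it is the codegree in $\sC$. Also $Dg_E=\dim(A_E)$. This gives (2) and the first part of (5). Statement (3) follows from (1) and (2).

The identity in (4) is the orthogonality of the real characters $\sigma\circ\dim$. It implies $Dz=\sum_X\Tr_{K/\bQ}(zd_X)\,d_X$ for $z\in K$. Hence $Dz$ is integral whenever $z$ lies in the inverse different.

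Finally, $|\sigma(d_X)|\le\FPdim(X)$, so $\sigma(D)\le\FPdim(\sC)$ for all $\sigma$. If $\FPdim(\sC)$ is rational, then by (2) the ratio $D/\FPdim(\sC)$ is an algebraic integer with all its conjugates in $(0,1]$. So it equals $1$.
\end{proof}

\section{Uncertainty Principle and the Conductor Criterion}\label{Sec: UP}

In this section, we show that a vector and its $S$-transform cannot both be concentrated on objects of trivial twist, if the vector transforms by a ramified character of the Galois group. We then apply this to the vector of dimensions.

\subsection{An Uncertainty Principle}

\begin{proposition}[Uncertainty principle]\label{Prop: UP}
Let $\rho$ be a unitary representation of $\SL_2(\bZ/M)$, and let $P$ be the projection onto the vectors fixed by all $U(b)$. Let $\chi$ be a character of $(\bZ/M)^\times$ of conductor $c$. Suppose that $\xi$ is fixed by all $L(b)$, and that $\rho(H(u))\xi=\chi(u)\xi$ for all units $u$. Then
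\[
\|P\xi\|^2\le\frac1c\,\|\xi\|^2 .
\]
\end{proposition}

\begin{proof}
Put $\phi(b)=\langle\rho(U(b))\xi,\xi\rangle$, so that $\|P\xi\|^2=\frac1M\sum_{b\in\bZ/M}\phi(b)$. For a divisor $e$ of $M$, let $\Sigma_e$ be the sum of $\phi(b)$ over those $b$ with $\gcd(b,M)=e$.

Take such a $b$ and a unit $u\equiv1\pmod e$. Then $u=1+bx$ for some $x$, and
\[
U(b)L(x)=\begin{pmatrix}u&b\\x&1\end{pmatrix}=L(xu^{-1})\,U(ub)\,H(u).
\]
Hence $\phi(b)=\chi(u)\phi(ub)$, and so $\Sigma_e=\chi(u)\Sigma_e$. If $c\nmid e$, we can choose $u$ with $\chi(u)\ne1$, and then $\Sigma_e=0$. What is left is the sum over the $M/c$ multiples $b$ of $c$, and $|\phi(b)|\le\|\xi\|^2$ for each of them.
\end{proof}

\begin{remark}
This kind of double coset computation is familiar from the theory of newforms, where it controls the Hecke eigenvalues at primes dividing the conductor of the character.
\end{remark}

\subsection{Spherical Categories}

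\begin{theorem}[Spherical Conductor Criterion]\label{Thm: spherical}
Let $\sD$ be a spherical fusion category whose dimension field has Galois group $\Gamma$ of order $n$. Then for every character $\chi$ of $\Gamma$,
\[
\sum_{E\in\Irr(\sD)}\Bigl|\widehat{f_E^{-1}}(\chi)\Bigr|^2\le\frac n{c_\chi}.
\]
\end{theorem}

\begin{proof}
Let $w=Se_\one$. Its coordinates $\dim(B)/\dim(\sD)$ lie in the dimension field. Write $A_\sigma$ for the object attached to the character $\sigma\circ\dim$. These $n$ objects are distinct, and Theorem~\ref{Thm: Ostrik} gives
\begin{equation}\label{Equ: columns}
Se_{A_\sigma}=\sigma(w).
\end{equation}
Put
\[
\xi=\sum_\sigma\chi(\sigma)\,\sigma(w)=S\sum_\sigma\chi(\sigma)\,e_{A_\sigma}.
\]
Then $\|\xi\|^2=n$. Since $\theta_{A_\sigma}=1$, the vector $\xi$ is fixed by $STS^{-1}=\rho(L(-1))$.

By Theorem~\ref{Thm: congruence}, the rational matrix $\rho(H(u))$ sends $w$ to $\sigma_u(w)$. So it sends $\sigma(w)$ to $\sigma\sigma_u(w)$, and $\xi$ to $\overline{\chi(u)}\,\xi$. Proposition~\ref{Prop: UP} gives $\|P\xi\|^2\le n/c_\chi$.

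The vectors $e_{A_E}$ are orthonormal and fixed by $T$. The coordinate of $\xi$ at $A_E$ is $\widehat{f_E^{-1}}(\chi)$, and the inequality follows.
\end{proof}

\subsection{Arbitrary Fusion Categories}

From now on we use the notation of \S\ref{Sec: sphericalization}. Applying Theorem~\ref{Thm: spherical} to $\tC$ loses a factor of $4$. The object $J$ lets us recover it when the conductor is odd.

\begin{theorem}[General Conductor Criterion]\label{Thm: general}
Let $\sC$ be a fusion category and let $\chi$ be a character of $\Gamma$. Then
\begin{equation}\label{Equ: all}
\sum_{E\in\Irr_+\cup\,\Irr_-}|\widehat{g_E}(\chi)|^2\le\frac{4n}{c_\chi}.
\end{equation}
If $c_\chi$ is odd, then for each sign
\begin{equation}\label{Equ: odd}
\sum_{E\in\Irr_\pm}|\widehat{g_E}(\chi)|^2\le\frac{n}{c_\chi}.
\end{equation}
\end{theorem}

\begin{proof}
Inequality \eqref{Equ: all} is Theorem~\ref{Thm: spherical} for $\sD=\tC$. We keep the notation of its proof.

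For a simple object $B$ of $Z(\tC)$, put $\epsilon(B)=S_{J,B}/S_{\one,B}\in\{\pm1\}$. Then
\begin{equation}\label{Equ: epsilon}
S_{J\otimes A,B}=\epsilon(B)\,S_{A,B}.
\end{equation}
By Equation \eqref{Equ: J}, $\epsilon(\one)=\epsilon(J)=-1$. By Theorem~\ref{Thm: Ostrik}, $\epsilon(A_E)=\pm1$ for $E\in\Irr_\pm$.

The objects $A_E$ have positive dimension and the objects $J\otimes A_E$ have negative dimension, so all of them are distinct. By Equation \eqref{Equ: J} and the balancing axiom, $\theta_J=\pm1$ and $\theta_{J\otimes A}=\pm\theta_A$. So $T^2$ fixes both $e_{A_E}$ and $e_{J\otimes A_E}$.

Fix a sign and put $v=S(e_\one\pm e_J)$. Its coordinates are $v_B=(1\pm\epsilon(B))\,w_B$. Equations \eqref{Equ: columns} and \eqref{Equ: epsilon} give
\[
\sigma(v)=S(e_{A_\sigma}\pm e_{J\otimes A_\sigma}),\qquad v_{J\otimes B}=-v_B,\qquad v_{A_E}=g_E\quad(E\in\Irr_\pm).
\]
Hence $\xi'=\sum_\sigma\chi(\sigma)\sigma(v)$ has squared norm $2n$, and it is fixed by $ST^2S^{-1}=\rho(L(-2))$. As before, $\rho(H(u))\xi'=\overline{\chi(u)}\,\xi'$.

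Let $M$ be the odd part of $N$, and restrict $\rho$ to the direct factor $\SL_2(\bZ/M)$. The matrices $U(b)$ and $L(b)$ of this factor have odd order, so they are powers of $U(2)$ and $L(2)$ in $\SL_2(\bZ/N)$. Since $c_\chi$ is odd, the restriction of $\chi$ to $(\bZ/M)^\times$ still has conductor $c_\chi$. Proposition~\ref{Prop: UP} therefore gives
\[
2\sum_{E\in\Irr_\pm}|\widehat{g_E}(\chi)|^2=\sum_{E\in\Irr_\pm}\left(|\xi'_{A_E}|^2+|\xi'_{J\otimes A_E}|^2\right)\le\frac{2n}{c_\chi}.\qedhere
\]
\end{proof}

\begin{corollary}\label{Cor: dimension}
Let $\sC$ be a fusion category and put $g=1/D$. Then for every character $\chi$ of $\Gamma$:
\begin{enumerate}[(1)]
\item $|\widehat g(\chi)|^2\le4/c_\chi$;
\item $|\widehat g(\chi)|^2\le1/c_\chi$, if $c_\chi$ is odd or $\sC$ is spherical;
\item $|\widehat g(\chi)|^2<4/c_\chi$, if $n=2$, $\chi\ne1$ and $D\notin\bQ$.
\end{enumerate}
\end{corollary}

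\begin{proof}
Each of the $n$ conjugates of the dimension character contributes $|\widehat g(\chi)|^2$ to the sums in Theorems~\ref{Thm: spherical} and~\ref{Thm: general}. This proves (1) and (2). In case (3), $\FPdim(\sC)$ is irrational by Proposition~\ref{Prop: basic}(5). So the character $\FPdim\in\Irr_+$ contributes a further positive term to Inequality \eqref{Equ: all}.
\end{proof}

\begin{example}
For $\YL$, we have $c_\chi=5$ and $\widehat g(\chi)=1/\sqrt5$, so the criterion is sharp.

Like the Schur product property in \cite{LPW21}, it fails for general fusion rings. Suppose that $K_0(\sC)$ has rank two, with $X^2=1+kX$ and $k\ge1$. Its two weights are conjugate quadratic numbers which differ by $k/\sqrt{k^2+4}$. For the corresponding quadratic character, Theorem~\ref{Thm: general} gives $\frac{n^2}2\cdot\frac{k^2}{k^2+4}\le\frac n2$. This is false for every $k\ge3$.
\end{example}

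\section{Categorical Property T}\label{Sec: T}

In this section, we classify the fusion categories of dimension at most $\sqrt2$. Fourier inversion reduces the problem to quadratic fields, which we describe first.

\begin{lemma}\label{Lem: quadratic}
Suppose that $n=2$ and $1<D<2$. Let $D'$ be the conjugate of $D$, and let $\chi$ be the nontrivial character of $\Gamma$. Then
\[
m=DD'\qquad\text{and}\qquad t=\frac{D}{D'}+\frac{D'}{D}
\]
are integers, $t\ge3$ and $K=\bQ(\sqrt{t^2-4})$. Moreover $m(t+2)$ is a perfect square, and with $g=1/D$,
\[
|\widehat g(\chi)|^2=\frac{t-2}m,\qquad m<D^2\,t .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{Prop: basic}(3), $D'>2>D$ and $D'/D$ is a unit. This unit is irrational and has norm $1$, which gives the first assertions. The others follow from $(D\pm D')^2=m(t\pm2)$ and $m=D^2\cdot D'/D$.
\end{proof}

\begin{theorem}[Categorical property T]\label{Thm: T}
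Let $\sC$ be a fusion category with $1<\dim(\sC)\le\sqrt2$. Then $\sC\simeq\YL$. In particular, every nontrivial fusion category satisfies
\[
\dim(\sC)\ge\frac{5-\sqrt5}{2}.
\]
\end{theorem}

\begin{proof}
Put $g=1/D\ge1/\sqrt2>0.707$. The algebraic integer $D$ is irrational, so $n\ge2$. By Fourier inversion and Proposition~\ref{Prop: basic}(3),
\begin{equation}\label{Equ: inversion}
g\le\frac1n\Bigl(1+\sum_{\chi\ne1}|\widehat g(\chi)|\Bigr).
\end{equation}
The field $K$ is real, so all its characters are even. A nontrivial even character of odd conductor has conductor at least $5$. Among the even characters of even conductor, one has conductor $8$, one has conductor $12$, and all the others have conductor at least $16$. By Corollary~\ref{Cor: dimension}, we thus have $|\widehat g(\chi)|\le1/2$ for $\chi\neq1$, with at most two exceptions, where the bounds are $1/\sqrt2$ and $1/\sqrt3$.

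If $n\ge4$, then Inequality \eqref{Equ: inversion} gives
\[
g\le\frac1n\Bigl(1+\frac1{\sqrt2}+\frac1{\sqrt3}+\frac{n-3}2\Bigr)<\frac12+\frac{0.79}n<0.7 .
\]
If $n=3$, the conductor is odd and at least $7$, so $g\le(1+2/\sqrt7)/3<0.6$. Hence $n=2$.

Let $c$ be the conductor of $K$, and take $m$ and $t$ from Lemma~\ref{Lem: quadratic}. Then $m<2t$. Note that $t=3,4,5$ correspond to $c=5,12,21$.

Suppose that $c$ is even and $c\ge12$. By Corollary~\ref{Cor: dimension}(3), $3t-6<m<2t$. So $t\le5$, which forces $t=4$ and $m=7$. But then $m(t+2)=42$ is not a square.

Suppose that $c=8$. Then $t\ge6$, and Corollary~\ref{Cor: dimension}(3) gives $2t-4<m<2t$. Since $K=\bQ(\sqrt2)$, the number $(2t-4)(t+2)=2(t^2-4)$ is a square. So is $m(t+2)$. Hence $2t-4=ak^2$ and $m=aj^2$, with the same square-free $a$ and with $j>k\ge1$. It follows that
\[
4>m-(2t-4)\ge a(2k+1)>2\sqrt{2t-4}\ge2\sqrt8,
\]
a contradiction.

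Therefore $c$ is odd. By Corollary~\ref{Cor: dimension}(2), $5t-10\le m<2t$. So $t=3$ and $m=5$, which means $D=(5-\sqrt5)/2$. Now $1/D+1/D'=1$, so $r=2$ by Proposition~\ref{Prop: basic}(1) and (3). By \cite{Ost03}, a fusion category of rank two is pointed or equivalent to $\Fib$ or $\YL$. Hence $\sC\simeq\YL$.
\end{proof}

\section{Fusion Categories of Prime Dimension}\label{Sec: Prime}

In this section, we classify the fusion categories of prime global dimension. Here integrality forces equality in the conductor criterion. The counting resembles the theory of exceptional characters of Brauer and Suzuki. We begin with two elementary lemmas.

\begin{lemma}\label{Lem: periods}
Let $p$ be a prime and let $K\subset\bQ(\zeta_p)$ have degree $n>1$. For $x\in K$, put
\[
V(x)=\frac1p\sum_{\chi\ne1}|\widehat x(\chi)|^2 .
\]
Let $x$ be an irrational integer of $K$, of degree $n/k$. Then $V(x)\ge n-1$, and $|\widehat x(\chi)|^2\ge k^2p$ for some $\chi\ne1$.
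\end{lemma}

\begin{proof}
Let $\eta$ be the trace of $\zeta_p$ down to $K$. Its conjugates form an integral basis of $K$. For $\chi\ne1$, the number $\widehat\eta(\chi)$ is a Gauss sum, of modulus $\sqrt p$. Write $x=\sum_\sigma a_\sigma\sigma(\eta)$, where the integers $a_\sigma$ are not all equal. Then $\widehat x(\chi)=\widehat\eta(\chi)\,b_\chi$, with $b_\chi=\sum_\sigma a_\sigma\overline{\chi(\sigma)}$. Hence
\[
V(x)=n\sum_\sigma a_\sigma^2-\Bigl(\sum_\sigma a_\sigma\Bigr)^2=\sum_{\{\sigma,\sigma'\}}(a_\sigma-a_{\sigma'})^2\ge n-1 .
\]
The function $a$ is constant on the cosets of the stabilizer of $x$, which has order $k$. So each $b_\chi/k$ is an algebraic integer. It is nonzero for some $\chi\ne1$, and then one of its conjugates has modulus at least $1$. That conjugate is $b_{\chi'}/k$ for some $\chi'\ne1$.
\end{proof}

\begin{lemma}\label{Lem: product}
Let $n\ge2$ and $0<\alpha<\beta$. Suppose that the real numbers $x_1,\dots,x_n$ have the same sum and the same sum of squares as the $n$ numbers $\alpha,\beta,\dots,\beta$. Then $x_1\cdots x_n\ge\alpha\beta^{n-1}$.
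\end{lemma}

\begin{proof}
Let $s$ be the mean. The Cauchy--Schwarz inequality gives
\[
(x_i-s)^2\le\frac{n-1}n\sum_j(x_j-s)^2=(s-\alpha)^2,
\]
so $x_i\ge\alpha$. Let $Q$ be the polynomial of degree at most two which agrees with $\log$ at $\alpha$, and to first order at $\beta$. The third derivative of $\log$ is positive, so $\log y-Q(y)$ has the sign of $(y-\alpha)(y-\beta)^2$. Therefore
\[
\sum_i\log x_i\ge\sum_iQ(x_i)=Q(\alpha)+(n-1)Q(\beta)=\log(\alpha\beta^{n-1}).\qedhere
\]
\end{proof}

\begin{proposition}\label{Prop: exceptional}
Let $\sC$ be a non-pointed fusion category of prime global dimension $p$. For $E\in\Irr(\tC)$, put $x_E=pg_E$.
\begin{enumerate}[(1)]
\item We have $K\subset\bQ(\zeta_p)$ and $1<n\le r<p$. Write $p=nh+1$.
\item We have $r\le n+h$.
\item There are exactly $n$ representations $E\in\Irr_-$ with $x_E\ne1$. They are Galois conjugate, and each of these $x_E$ is a unit with $V(x_E)=n-1$.
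\end{enumerate}
\end{proposition}

\begin{proof}
(1) A fusion category of prime Frobenius--Perron dimension is pointed \cite[Corollary 8.30]{ENO05}. So $\FPdim(\sC)$ is irrational by Proposition~\ref{Prop: basic}(5), and $n>1$. The conjugates of $d_X^2$ have mean at least $1$, with equality only if $d_X=\pm1$. As some $d_X$ is irrational, we get $r<p$. By Proposition~\ref{Prop: basic}(4), no prime other than $p$ ramifies in the abelian field $K$. Its degree $n\le r$ is prime to $p$, so $K\subset\bQ(\zeta_p)$.

(2) By Proposition~\ref{Prop: basic}(4),
\[
\sum_X|\widehat{d_X}(\chi)|^2=np\qquad\text{for every }\chi .
\]
Summing over $\chi\ne1$ gives $\sum_XV(d_X)=n(n-1)$. By Lemma~\ref{Lem: periods}, at most $n$ of the $d_X$ are irrational. For $\chi=1$, each rational $d_X$ contributes at least $n^2$. So at most $\lfloor p/n\rfloor=h$ of them are rational.

(3) By Proposition~\ref{Prop: basic}, the $x_E$ are totally positive integers of $K$ dividing $p$, and
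\begin{equation}\label{Equ: class}
\sum_{E\in\Irr_-}(\dim E)\,x_E=p .
\end{equation}
This sum has at least two terms, so a rational $x_E$ in it equals $1$. Since $\sum_{E\in\Irr_-}\dim E\le r<p$, some $x=x_E$ is irrational. Let $n/k$ be its degree. Every conjugate of $x$ occurs in the sum.

Each $\chi\ne1$ has the odd conductor $p$, so Inequality \eqref{Equ: odd} reads
\begin{equation}\label{Equ: prime}
\sum_{E\in\Irr_-}|\widehat{x_E}(\chi)|^2\le np .
\end{equation}
For the character provided by Lemma~\ref{Lem: periods}, the conjugates of $x$ contribute at least $(n/k)\,k^2p$. Hence $k=1$.

Summing Inequality \eqref{Equ: prime} over $\chi\ne1$ gives $\sum_{E\in\Irr_-}V(x_E)\le n(n-1)$. By Lemma~\ref{Lem: periods}, the $n$ conjugates of $x$ already use up this bound. So $V(x)=n-1$, and no other term of Equation \eqref{Equ: class} is irrational.

Finally, $p$ is totally ramified in $K$ and $x$ divides $p$. If $x$ were not a unit, $p$ would divide $\Tr_{K/\bQ}(x)$. But $0<\Tr_{K/\bQ}(x)<p$, because Equation \eqref{Equ: class} also contains the term $1$ of the dimension character.
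\end{proof}

\begin{theorem}[Prime Dimension Classification]\label{Thm: prime}
Let $\sC$ be a fusion category whose global dimension is a prime $p$. Then either $\sC$ is pointed, or $p=5$ and $\sC\simeq\Fib\boxtimes\YL$.
\end{theorem}

\begin{proof}
Suppose that $\sC$ is not pointed. Let $\ell$ be the common dimension of the $n$ representations in Proposition~\ref{Prop: exceptional}(3). Let $x$ be one of the corresponding units, and let $s$ be its trace. Let $q$ be the sum of the dimensions of the other members of $\Irr_-$. These include the conjugates of the dimension character, so
\begin{equation}\label{Equ: count}
q\ge n,\qquad \ell s+q=p,\qquad \ell^2n+q\le r\le n+h .
\end{equation}
The conjugates of $x$ are positive and have product $1$. Since $V(x)=n-1$,
\begin{equation}\label{Equ: variance}
\sum_\sigma\Bigl(\sigma(x)-\frac sn\Bigr)^2=\frac{p(n-1)}n .
\end{equation}

\emph{The case $n\ge3$.} By \eqref{Equ: count}, $h\ge\ell^2n$. Hence $p-1\ge n^2$ and $h/\ell\ge\sqrt{nh}=\sqrt{p-1}$. Also
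\[
\ell s=p-q\ge(n-1)h+1+(\ell^2-1)n\ge(n-1)h+\ell .
\]
So $s\ge(n-1)\sqrt{p-1}+1$. As $\sqrt p-\sqrt{p-1}<\frac1{2n}$, we obtain
\[
\alpha:=\frac{s-(n-1)\sqrt p}{n}>\frac1{2n}.
\]
Put $\beta=\alpha+\sqrt p$. By Equation \eqref{Equ: variance}, the conjugates of $x$ have the same sum and sum of squares as $\alpha,\beta,\dots,\beta$. Lemma~\ref{Lem: product} gives
\[
1\ge\alpha\beta^{n-1}>\frac p{2n}>\frac n2,
\]
which is impossible.

\emph{The case $n=2$.} Equation \eqref{Equ: variance} says that $s^2-4=p$. So $s=3$ and $p=5$. Then \eqref{Equ: count} gives $\ell=1$, $q=2$ and $r=4$.

It remains to identify $\sC$. We follow \cite[Example 5.1.2(v)]{Ost19} to find the fusion rules, and then construct a spherical structure. Put $\varphi=(1+\sqrt5)/2$.

Both $\Irr_+$ and $\Irr_-$ contain a character, so each consists of four characters, and $K_0(\tC)$ is commutative. The four numbers $x_E$ with $E\in\Irr_+$ are totally positive integers of $\bQ(\sqrt5)$ with sum $5$. One of them is $5/\FPdim(\sC)$, which is irrational and smaller than $1$. An irrational totally positive quadratic integer has trace at least $3$. So the four numbers are $\varphi^{-2},\varphi^2,1,1$. Thus $\FPdim(\sC)=5\varphi^2$, and the character $\FPdim$ takes values in $\bZ[\varphi]$.

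Let $y$ run over the Frobenius--Perron dimensions of the three nontrivial simple objects, and let $y'$ be the conjugate of $y$. Then $\sum y^2=5\varphi^2-1<13$ and $\sum y'^2=5\varphi^{-2}-1<1$. So each $y$ is $\varphi$ or $\varphi^2$, and the three values are $\varphi,\varphi,\varphi^2$.

Let $X$ and $Y$ be the simple objects of Frobenius--Perron dimension $\varphi$. One of them is the nontrivial summand of $X\otimes X^*$, so it is self-dual, and hence both are. Then $X\otimes Y$ does not contain $\one$, so it is the remaining simple object. By Frobenius reciprocity, $X^2=1+X$ and $Y^2=1+Y$.

The lifts of $X$ to $\tC$ are self-dual, because duality preserves dimensions. The square of a lift is therefore $\one$ plus a lift of $X$. So one of the two lifts satisfies $\widetilde X^2=1+\widetilde X$. Choose $\widetilde Y$ in the same way. Since $K_0(\tC)$ is commutative, the objects $\one,\widetilde X,\widetilde Y,\widetilde X\otimes\widetilde Y$ span a fusion subcategory. The forgetful functor maps it equivalently onto $\sC$, so $\sC$ is spherical. By \cite[Example 5.1.2(v)]{Ost19}, the only non-pointed spherical category of dimension $5$ is $\Fib\boxtimes\YL$.
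\end{proof}

\section{Applications and Conclusions}\label{Sec: Application}

In this section, we give two more consequences of the criterion and explain where the method stops.

\subsection{Spherical Categories of Dimension Below Two}

\begin{theorem}\label{Thm: below two}
The global dimensions of spherical fusion categories in the interval $(1,2)$ are exactly the following:
\[
\begin{array}{c|c|c}
\text{dimension}&\text{value}&\text{attained by}\\ \hline
(5-\sqrt5)/2&1.3819\ldots&\YL\\
7/\bigl(4\cos^2(\pi/14)\bigr)&1.8411\ldots&\text{a Galois conjugate of }\mathrm{PSU}(2)_5\\
(15-5\sqrt5)/2&1.9098\ldots&\YL\boxtimes\YL
\end{array}
\]
\end{theorem}

\begin{proof}
Let $\sC$ be spherical with $1<D<2$, and put $g=1/D>1/2$. Then $n\ge2$. Inequality \eqref{Equ: inversion} and Corollary~\ref{Cor: dimension}(2) give
\begin{equation}\label{Equ: half}
\frac n2<1+\sum_{\chi\ne1}c_\chi^{-1/2}.
\end{equation}

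\emph{The case $n\ge4$.} Only one nontrivial even character has conductor below $7$. So the right side of \eqref{Equ: half} is at most $1+5^{-1/2}+(n-2)7^{-1/2}$, which excludes $n\ge6$. For $n=5$ the conductors are at least $11$, and \eqref{Equ: half} fails again.

Let $n=4$. If the conductor $5$ does not occur, the three conductors are at least $(8,12,12)$. If it occurs, they are at least $(5,8,40)$ for a biquadratic field and at least $(5,15,15)$ for a cyclic field. In each case $\sum_{\chi\ne1}c_\chi^{-1/2}<0.97$, which contradicts \eqref{Equ: half}.

\emph{The case $n=3$.} Let $c$ be the conductor of $K$, and let $g_2,g_3$ be the other conjugates of $g$. For $\chi\ne1$,
\[
\frac1c\ge|\widehat g(\chi)|^2=\Bigl(g-\frac{g_2+g_3}2\Bigr)^2+\frac34(g_2-g_3)^2,
\]
and the right side is symmetric in $g,g_2,g_3$. Hence $g_2,g_3>\frac12-\frac2{\sqrt{3c}}$ and $g_2+g_3>1-\frac2{\sqrt c}$.

If $g_2,g_3\ge a>0$ and $g_2+g_3\ge b$, then $g_2g_3\ge a(b-a)$. For $c\ge9$ we can take $(a,b)=(0.115,0.333)$, so the norm of $D$ is less than $80$. For $c=7$ we can take $(a,b)=(0.063,0.244)$, so the norm is less than $176$.

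By Proposition~\ref{Prop: basic}(4), this norm is divisible by the discriminant $c^2$. So $c=7$. The primes $2$ and $3$ are inert in $K$, so the norm is $49$ and $D$ generates the different. Then $\Tr_{K/\bQ}(g)$ is a positive integer. By Proposition~\ref{Prop: basic}(1) and (3), it equals $1$ and $r=3$. By \cite[Theorem 1.1]{Ost15}, a spherical category of rank three with cubic dimension field is a conjugate of $\mathrm{PSU}(2)_5$. This gives the second value.

\emph{The case $n=2$.} Let $c$ be the conductor of $K$. Lemma~\ref{Lem: quadratic} and Corollary~\ref{Cor: dimension}(2) give $c(t-2)\le m<4t$. If $c\ge8$, then $t=3$, which corresponds to $c=5$. So $c=5$ and $t<10$, whence $t\in\{3,7\}$. Since $m(t+2)$ is a square, $(t,m)$ is $(3,5)$ or $(7,25)$. These are the first and third values.
\end{proof}

\subsection{Upper Bound on the Degree}

\begin{proposition}\label{Prop: degree}
For every fusion category $\sC$, we have $[K:\bQ]\le64\dim(\sC)^4$. In particular, the global dimensions lying in a bounded interval have bounded degree.
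\end{proposition}

\begin{proof}
There are at most $y^2$ primitive Dirichlet characters of conductor at most $y$. So the $k$-th smallest conductor among the characters of $\Gamma$ is at least $\sqrt k$. With $g=1/D$, Corollary~\ref{Cor: dimension}(1) gives
\[
\frac1{D^2}\le\sum_\sigma\sigma(g)^2=\frac1n\sum_\chi|\widehat g(\chi)|^2\le\frac4n\sum_{k=1}^n\frac1{\sqrt k}\le\frac8{\sqrt n}.\qedhere
\]
\end{proof}

By Proposition~\ref{Prop: degree}, global dimensions can accumulate only if some of their Galois conjugates tend to infinity. Corollary~\ref{Cor: dimension} does not exclude this. The algebraic integers $\sqrt5\,(1-\varphi^{-2k})$, $k\ge1$, satisfy it with equality at the character of conductor $5$, and they converge to $\sqrt5$. The first two are $\dim(\YL)$ and $\dim(\YL\boxtimes\YL)$. They make a natural test case for the discreteness question of \cite{ENO05}.

\begin{question}
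Is $\sqrt5\,(1-\varphi^{-2k})$ the global dimension of a fusion category for only finitely many $k$?
\end{question}

\end{document}
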